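\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}
\newtheorem{prob}[teo]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\mh}{\mathbb{H}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mV}{\mathbb{V}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Dim}{\noindent{\it Proof.\ }}
\newcommand{\cvd}{\hfill$\Box$\medskip}

\title[Analytic families and totally geodesic surfaces]{Analytic families and totally geodesic surfaces in hyperbolic $3$-manifolds of bounded volume}
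\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the total area, and hence the number, of the immersed totally geodesic surfaces in a non-arithmetic hyperbolic $3$-manifold is bounded in terms of its volume alone. For a one-cusped manifold $M$ we determine these surfaces in all but finitely many Dehn fillings: they come from the closed totally geodesic surfaces of $M$ whose character is constant on the geometric component of the character variety. In particular, all but finitely many surgeries on a hyperbolic two-bridge knot contain no totally geodesic surface. The proofs treat the holonomies of the fillings as points of one algebraic family. The obstruction is found at a point of this family other than the complete structure, possibly defined over a non-Archimedean field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{INTRO}

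A non-arithmetic hyperbolic $3$-manifold of finite volume contains only finitely many immersed totally geodesic surfaces. This was proved by Margulis and Mohammadi \cite{MM} for closed manifolds, and by Bader, Fisher, Miller and Stover \cite{BFMS} in general. Both proofs argue by contradiction in a fixed manifold. They leave two questions open: whether the number of these surfaces is controlled by the volume, and which surfaces occur in the Dehn fillings of a given cusped manifold.

We approach both questions through algebraic families of holonomies, a point of view also taken by Baseilhac and Benedetti \cite{BB}. They extend an invariant, first defined only at the complete structure of a cusped manifold, to a regular function on an algebraic family of holonomies, and they control this family by means of the Dehn fillings that accumulate at the complete structure. We obtain the following.

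\smallskip
{\bf A bound by the volume:} The totally geodesic surfaces of a non-arithmetic manifold have total area bounded by a function of the volume.

\smallskip
{\bf Dehn fillings of one-cusped manifolds:} Apart from finitely many slopes, a filling contains no totally geodesic surfaces other than those of the cusped manifold which keep their shape along the whole geometric component.

\smallskip
{\bf Analytic families:} To every sequence of fillings we attach a limit point of the family of pairs of holonomies, over a complete valued field. The totally geodesic surfaces of the fillings leave a trace at this point, and a rigidity statement shows that this trace can only be atomic.

\smallskip
We now state the results precisely. All hyperbolic $3$-manifolds are connected, oriented, complete and of finite volume. Totally geodesic surfaces are immersed and of finite area, and may be non-compact or non-orientable (see Section \ref{PLANES}).

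\subsection{Manifolds of bounded volume}

\begin{teo}\label{main1}
(1) For every $V>0$ there is a constant $A(V)$ such that, in every non-arithmetic hyperbolic $3$-manifold of volume at most $V$, the totally geodesic surfaces have total area at most $A(V)$. In particular there are at most $A(V)/2\pi$ of them.

\smallskip
(2) If a cusped hyperbolic $3$-manifold contains no totally geodesic surface, then neither does any manifold obtained by filling some of its cusps along sufficiently long slopes.
\end{teo}

{\bf Comments:}

{\bf a)} Both hypotheses in (1) are needed. An arithmetic manifold that contains one totally geodesic surface contains infinitely many \cite{Re}, and a covering of degree $d$ multiplies the total area by $d$.

{\bf b)} The constant does not depend on the injectivity radius or on the trace field, neither of which is controlled by the volume. Our proof does not compute it.

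\subsection{Dehn fillings of one-cusped manifolds}\label{I-cusped}
Let $M$ have one cusp. Fix a lift $\rho_0$ of its holonomy to $SL(2,\C)$. The {\it geometric component} $X_0(M)$ is the irreducible component of the $SL(2,\C)$-character variety that contains the character of $\rho_0$. It is a curve defined over $\Qb$. For all but finitely many slopes $s$ the filling $M(s)$ is hyperbolic, and its holonomy lifts to a representation $\rho_s$ of $\pi_1(M)$ near $\rho_0$, with character in $X_0(M)$.

We call a closed totally geodesic surface $S$ of $M$ {\it rigid} if the trace of every element of its group $\Delta$ is a constant function on $X_0(M)$. Then $\rho_s$ and $\rho_0$ have conjugate restrictions to $\Delta$. So $\rho_s(\Delta)$ acts cocompactly on a unique plane, which projects to a totally geodesic surface $S(s)$ of $M(s)$. Rigid surfaces are an instance of the geometric isolation studied in \cite{NR}.

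\begin{teo}\label{main2}
Let $M$ be a one-cusped hyperbolic $3$-manifold. For all but finitely many slopes $s$, the totally geodesic surfaces of $M(s)$ are exactly the surfaces $S(s)$, where $S$ ranges over the rigid surfaces of $M$.
\end{teo}

\begin{cor}\label{twobridge}
All but finitely many Dehn surgeries on a hyperbolic two-bridge knot contain no totally geodesic surface.
\end{cor}

The manifold $M$ is allowed to be arithmetic. For example, the figure-eight knot complement contains infinitely many closed totally geodesic surfaces, and the corollary applies to it.

\subsection{Relation with earlier work}
Before \cite{MM,BFMS}, finiteness was proved for hybrid manifolds in \cite{FLMS}. For hybrids, an explicit bound that also involves the gluing data is given in \cite{LM}. Trace fields were used to exclude totally geodesic surfaces in \cite{Ca}, and to show that infinitely many twist knot complements contain exactly one in \cite{LP}. To our knowledge there was no bound in terms of the volume alone, and no description valid for almost all fillings of an arbitrary one-cusped manifold.

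\smallskip
{\bf The method in a fixed manifold.} In \cite{MM,BFMS}, infinitely many surfaces equidistribute by \cite{Ra,MoS}. Each surface has a real character, so it gives an invariant vector for any Galois conjugate of the holonomy. In the limit these vectors contradict a superrigidity theorem. We follow this scheme, and Section \ref{RIGID} is a version of that theorem suited to our situation.

\smallskip
{\bf The method in a family.} For a sequence of fillings $M_n\to M$ the lattices and the trace fields change, and $M$ itself may be arithmetic. So no Galois conjugate of the holonomy of $M$ is of use. Instead we work with a whole family of holonomies, as is also done in \cite{BB}. The holonomies of the $M_n$ and all their conjugates are points of the variety of representations of $\pi_1(M)$, and the conditions needed for superrigidity are expressed by regular functions on it. The product formula gives, for each $n$, a place where these functions do not degenerate. For Theorem \ref{main2} we also strengthen the density of the Dehn fillings in the geometric component, which underlies the ``rich components'' of \cite{BB}: a non-constant regular function on $X_0(M)$ defined over $\Qb$ is real at only finitely many fillings.

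Several other ideas are borrowed. Limits of rescaled absolute values go back to \cite{MS,Ber}. Lemma \ref{heights} (2) is an elementary case of Breuillard's height gap \cite{Br}. Superrigidity arguments over fields that are not locally compact are developed in \cite{BDL}. The theorem of Bombieri, Masser and Zannier was applied to Dehn filling points by Jeon \cite{Je}.

\subsection{Plan of the paper}
In Section \ref{PLANES} we fix our conventions on planes and measures, and define {\it filling sequences}. Both theorems rest on the following statement.

\begin{prop}\label{key}
Let $(M_n,\rho_n)$ be a filling sequence with limit $M$, and let $\Sigma_n$ be a non-empty finite union of totally geodesic surfaces of $M_n$. Then $M$ contains a totally geodesic surface, with group $\Delta$, such that along a subsequence:
\begin{enumerate}
\item the area of $\Sigma_n$ is bounded;
\item $\rho_n(\Delta)$ fixes an oriented plane lying over $\Sigma_n$.
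\end{enumerate}
\end{prop}

In Section \ref{FAMILY} we construct the limit point of the analytic family. In Section \ref{RIGID} we prove the rigidity statement. In Section \ref{LIMIT} we prove Proposition \ref{key} and Theorem \ref{main1}. Section \ref{CUSPED} contains the proof of Theorem \ref{main2}, and Section \ref{EXAMPLES} the examples, including Corollary \ref{twobridge}.

\smallskip
{\bf Notations.} We put $G=PSL(2,\C)$, $H=PSL(2,\R)$ and $S^2=\partial\mh^3$, and we fix a point $o$ on the plane preserved by $H$. The algebraic closure $\Qb$ is taken inside $\C$, and $h$ is the absolute logarithmic Weil height. A {\it valued field} is $\R$, $\C$, or a separable complete non-Archimedean field of any characteristic. The space of probability measures on $Y$ is $\Prob(Y)$.

\section{Planes, measures and filling sequences}\label{PLANES}

{\bf Planes.} Let $\mV$ be the real vector space of Hermitian forms on $\C^2$. The quadratic form $-\det$ has signature $(3,1)$ and is preserved by $G$; denote its polar form by $\langle\ ,\ \rangle$. Put
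$$\Pp=\{v\in\mV \mid \langle v,v\rangle=1\}\cong G/H .$$
We identify $v\in\Pp$ with the oriented circle of $S^2$ on which it vanishes, and with the oriented plane bounded by this circle. Define a linear form $B_v$ on $\C^2\otimes\C^2$ by $B_v(y\otimes\bar y')=v(y,y')$. Then
\begin{equation}\label{equivB}
B_{gv}\circ(g\otimes\bar g)=B_v\qquad\text{for } g\in SL(2,\C).
\end{equation}
By Schur's lemma, the linear forms invariant under an irreducible subgroup of $SL(2,\C)$ make a space of dimension at most one. This gives:

\begin{lem}\label{schur}
An irreducible subgroup of $SL(2,\C)$ fixes at most two points $\pm v$ of $\Pp$. If it fixes $v$ and has algebraic entries, then $B_v$ is proportional to a form with algebraic coefficients.
\end{lem}

{\bf Surfaces.} Let $M=\Gamma\backslash\mh^3$. A plane $v$ is {\it periodic} if its stabilizer $\Gamma_v$ is a lattice in $G_v\cong H$. Its image in $M$ is then called a {\it totally geodesic surface}, with {\it group} $\Gamma_v$. The area of the surface is that of the quotient of the plane by the stabilizer of $\{\pm v\}$; it is at least $2\pi$. The group $\Gamma_v$ is finitely generated, so there are countably many periodic planes by Lemma \ref{schur}. Each has a closed and discrete $\Gamma$-orbit in $\Pp$.

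\smallskip
{\bf Measures.} Fix a Haar measure on $H$. Radon measures $m$ on $\Pp$ then correspond to right $H$-invariant Radon measures $\tilde m$ on $G$, and this correspondence is a homeomorphism for the vague topologies. If $m$ is $\Gamma$-invariant, $\tilde m$ descends to $\Gamma\backslash G$, and we call its total measure there the {\it mass} of $m$.

Let $\Sigma$ be a non-empty finite union of totally geodesic surfaces of $M$, and let $P\subset\Pp$ be the set of all oriented planes lying over $\Sigma$. Put
$$m_\Sigma=\frac1{\area(\Sigma)}\sum_{v\in P}\delta_v .$$
We normalize the Haar measure of $H$, independently of $M$ and $\Sigma$, so that $m_\Sigma$ has mass $1$. The map $g\mapsto go$ sends the associated measure on $\Gamma\backslash G$ to the normalized area measure of $\Sigma$.

The group $H$ is generated by unipotent elements, and it is a maximal connected subgroup of $G$. So Ratner's classification of invariant measures takes the following form.

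\begin{teo}[\cite{Ra}]\label{ratner}
A $\Gamma$-invariant Radon measure on $\Pp$ of finite mass is the sum of a $G$-invariant measure and of an atomic measure carried by periodic planes.
\end{teo}

{\bf Filling sequences.} Let $M=\Gamma\backslash\mh^3$ be non-compact, and let $\rho_0:\Gamma\to SL(2,\C)$ be a lift of the inclusion.

\begin{defi}\label{filling}{\rm A {\it filling sequence} with limit $M$ is a sequence of representations $\rho_n:\Gamma\to SL(2,\C)$, $n\geq1$, such that:
\begin{itemize}
\item[(F1)] $\rho_n$ converges pointwise to $\rho_0$;
\item[(F2)] the image $\Gamma_n$ of $\rho_n$ in $G$ is a torsion-free lattice, the manifolds $M_n=\Gamma_n\backslash\mh^3$ have bounded volume, and $\Gamma_n\to\Gamma$ in the Chabauty topology;
\item[(F3)] there is a parabolic element $\mu\in\Gamma$ with $\tr^2\rho_n(\mu)\neq4$ for all $n\geq1$.
\end{itemize}}
\end{defi}

We use two facts due to J{\o}rgensen and Thurston (\cite[Chapters 5 and 6]{Th}, \cite[Chapter E]{BP}).
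\begin{itemize}
\item Fill a fixed non-empty set of cusps of $M$ along slopes that tend to infinity on each of them. After discarding finitely many terms, the holonomies form a filling sequence with limit $M$.
\item Every infinite sequence of pairwise non-isometric hyperbolic $3$-manifolds of bounded volume has a subsequence of this form.
\end{itemize}
In (F3) one takes $\mu$ in a filled cusp. The holonomies lift to $SL(2,\C)$ near $\rho_0$ because $\Gamma$ is finitely presented.

\section{The analytic family of a filling sequence}\label{FAMILY}

In this section $(\rho_n)$ is a filling sequence with limit $M=\Gamma\backslash\mh^3$.

\subsection{The family and its heights}
Choose $a,b\in\Gamma$ generating a free group of rank two whose non-trivial elements are all loxodromic. Denote by $\lambda_n(\gamma)$ an eigenvalue of $\rho_n(\gamma)$. After discarding finitely many terms and conjugating by a convergent sequence, we can assume that for all $n\geq0$
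\begin{equation}\label{normal}
\rho_n(a)=\begin{pmatrix}\lambda_n(a)&1\\0&\lambda_n(a)^{-1}\end{pmatrix},\qquad
\rho_n(b)=\begin{pmatrix}\lambda_n(b)&0\\ *&\lambda_n(b)^{-1}\end{pmatrix},
\end{equation}
and that these two matrices generate an irreducible group.

Fix generators $\gamma_1,\dots,\gamma_r$ of $\Gamma$. Let $R$ be the coordinate ring over $\Z$ of the scheme ${\rm Hom}(\Gamma,SL_2)^2$. It is generated by $8r$ matrix entries, and it carries a universal pair of representations $\Theta_1,\Theta_2:\Gamma\to SL(2,R)$. The pair $(\rho_n,\bar\rho_n)$ is a point $x_n$ of this scheme, and we write $f(x_n)$ for the value of $f\in R$ at it.

Let $T\subset\Gamma$ be the finite set made of $a,b,ab$, of the elements $\gamma_i,a\gamma_i,b\gamma_i,ab\gamma_i$, and of
$$w_1=abab^{-1},\qquad w_2=aba^{-1}b^{-1},\qquad w_3=a^2 .$$
The traces of a lattice in $G$ are algebraic \cite[Theorem 3.1.2]{MR}, so we can put
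$$E_n=\sum_{\gamma\in T}h(\lambda_n(\gamma)).$$

\begin{lem}\label{heights}
(1) For every $f\in R$ the number $f(x_n)$ is algebraic, and $h(f(x_n))\leq C_f(1+E_n)$ for a constant $C_f$ independent of $n$.

(2) $\liminf_n E_n>0$.
\end{lem}

\Dim (1) The entry $*$ in \eqref{normal} is a Laurent polynomial in $\lambda_n(a)$, $\lambda_n(b)$ and $\lambda_n(ab)$. By irreducibility, the images of $1,a,b,ab$ form a basis of the $2\times2$ matrices. Hence $\rho_n(\gamma_i)$ is determined by the traces of $\gamma_i,a\gamma_i,b\gamma_i,ab\gamma_i$ through a non-singular linear system. By Cramer's rule its entries are the values of fixed rational functions over $\Q$ at the $\lambda_n(\gamma)$, $\gamma\in T$. The claim follows from the elementary inequalities for heights of sums, products and quotients, and from $h(\bar y)=h(y)$.

(2) Apply the identity $\tr g\,\tr g'=\tr(gg')+\tr(gg'^{-1})$ to the images of $a$ and $bab^{-1}$. It gives
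\begin{equation}\label{traceid}
\tr\rho_n(w_1)+\tr\rho_n(w_2)-\tr\rho_n(w_3)=2 .
\end{equation}
Suppose that $E_n\to0$ along a subsequence. For large $n$ the $\rho_n(w_j)$ are loxodromic, so the $\lambda_n(w_j)$ are not roots of unity. Bilu's theorem \cite{Bi} states that the Galois orbits of non-zero algebraic numbers which are not roots of unity, and whose heights tend to $0$, equidistribute on the unit circle. So the uniform probability measures on the Galois orbits of the triples $(\lambda_n(w_j))_{j}$ subconverge to a measure on $(S^1)^3$ whose three marginals are Haar measures. By \eqref{traceid}, the equation
$$(y_1+y_1^{-1})+(y_2+y_2^{-1})-(y_3+y_3^{-1})=2$$
holds on its support. Integrating it gives $0=2$. \cvd

\subsection{The limit point}

\begin{defi}\label{admissible}{\rm Let $K$ be a valued field. A pair of representations $\theta_1,\theta_2:\Gamma\to SL(2,K)$ is {\it admissible} if:
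\begin{itemize}
\item[(A1)] neither of them preserves a set of one or two points of $\mP^1(K)$;
\item[(A2)] $\theta_1(\Gamma)$ is unbounded;
\item[(A3)] $\tr^2\theta_1(c)\neq\tr^2\theta_2(c)$ for some $c\in\Gamma$;
\item[(A4)] $\tr^2\theta_1(\mu)\neq4$ for some parabolic $\mu\in\Gamma$.
\end{itemize}}
\end{defi}

The limit $(\rho_0,\bar\rho_0)$ of the points $x_n$ in the usual topology is not admissible, as it fails (A4). We get an admissible limit by changing the absolute value.

\begin{prop}\label{limitpoint}
After passing to a subsequence, there are absolute values $|\cdot|_n$ on $\Qb$, a valued field $K$ and a $K$-point $x=(\theta_1,\theta_2)$ of the family such that:
\begin{enumerate}
\item $|f(x_n)|_n\to|f(x)|$ for every $f\in R$, and the values $f(x)$ generate a dense subfield of $K$;
\item if $K$ is non-Archimedean, then $|y+y'|_n\leq c_n\max(|y|_n,|y'|_n)$ for all $y,y'$, with $c_n\to1$;
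\item the pair $(\theta_1,\theta_2)$ is admissible.
\end{enumerate}
\end{prop}

\Dim The squared traces of $\Gamma$ generate its invariant trace field, which is not real \cite[Chapter 3]{MR}. Choose $c\in\Gamma$ with $\tr^2\rho_0(c)\notin\R$, take $\mu$ as in (F3), and define $F\in R$ by
$$F=\big(\tr^2\Theta_1(c)-\tr^2\Theta_2(c)\big)\big(\tr^2\Theta_1(\mu)-4\big)\prod_{j=1,2}\big(\tr\Theta_j([a^2,b^2])-2\big).$$
By (F1) and (F3), $F(x_n)\neq0$ for large $n$.

Fix such an $n$, and a number field $k$ containing the coordinates of $x_n$ and the $\lambda_n(\gamma)$, $\gamma\in T$. For a place $\wp$ of $k$, let $|\cdot|_\wp$ extend the standard absolute value of $\Q$ below it, and put $d_\wp=[k_\wp:\Q_\wp]/[k:\Q]$. Thus $h(y)=\sum_\wp d_\wp\log^+|y|_\wp$. Define
$$e_\wp=\sum_{\gamma\in T}\big|\log|\lambda_n(\gamma)|_\wp\big|,\qquad
b_\wp=\varepsilon_\wp+\log^+|F(x_n)^{-1}|_\wp+\sum_f\log^+|f(x_n)|_\wp .$$
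Here $f$ runs over the $8r$ generators of $R$, and $\varepsilon_\wp$ is $1$ if $\wp$ is Archimedean and $0$ otherwise. We have $\sum_\wp d_\wp e_\wp=2E_n$. By both parts of Lemma \ref{heights}, there is a constant $C$ such that for all large $n$
$$\sum_\wp d_\wp b_\wp\leq C\sum_\wp d_\wp e_\wp .$$
Hence there is a place $\wp=\wp_n$ with $e_\wp>0$ and $b_\wp\leq Ce_\wp$. Note that $b_\wp>0$. Indeed, if $b_\wp=0$ then $\wp$ is finite and $\rho_n$ is integral at $\wp$, so its eigenvalues are units and $e_\wp=0$.

Passing to a subsequence, we are in one of three cases:
\begin{itemize}
\item the $\wp_n$ are Archimedean and $b_{\wp_n}$ is bounded;
\item the $\wp_n$ are Archimedean and $b_{\wp_n}\to\infty$;
\item the $\wp_n$ are finite.
\end{itemize}
Put $t_n=1$ in the first case and $t_n=1/b_{\wp_n}$ in the other two. Let $|\cdot|_n$ be an extension to $\Qb$ of the absolute value $|\cdot|_{\wp_n}^{t_n}$. The inequality in (2) holds with $c_n=2^{t_n}$ in the second case and with $c_n=1$ in the third.

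In all cases $t_nb_{\wp_n}$ is bounded and at least $1$. So $|f(x_n)|_n$ is bounded for every $f\in R$, the sequence $|F(x_n)|_n$ is bounded away from $0$, and $t_ne_{\wp_n}\geq1/C$. Passing to a subsequence, there are $\gamma_0\in T$ and $\kappa>1$ such that each $\rho_n(\gamma_0)$ has an eigenvalue $\lambda$ with $|\lambda|_n\geq\kappa$.

The ring $R$ is countable, so we can also assume that $|f(x_n)|_n$ converges for every $f\in R$. The limit is a multiplicative seminorm on $R$, whose kernel is a prime ideal. Let $K$ be the completion of the fraction field of the quotient, and $x:R\to K$ the natural map. The field $K$ is $\R$ or $\C$ in the first case, by Ostrowski's theorem, and it is non-Archimedean in the other two. This proves (1) and (2).

We have $|\tr\theta_1(\gamma_0^j)|\geq\kappa^j-1$ for all $j\geq1$, which gives (A2). Moreover $F(x)\neq0$, which gives (A3) and (A4). If $\theta_j$ preserved a set of one or two points, then $\theta_j(a^2)$ and $\theta_j(b^2)$ would have a common eigenvector, and their commutator would have trace $2$. So $F(x)\neq0$ also gives (A1). \cvd

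\section{Rigidity over valued fields}\label{RIGID}

Let $K$ be a valued field and $W$ a finite-dimensional $K$-vector space. When $K$ is non-Archimedean, all seminorms are required to be ultrametric. Denote by $\Nn(W)$ the set of non-zero seminorms on $W$ up to positive factors. Normalize them so that their maximum on a fixed basis is $1$. They are then uniformly Lipschitz, and $K$ is separable, so the topology of pointwise convergence makes $\Nn(W)$ compact and metrizable. The group $GL(W)$ acts on it by homeomorphisms.

\begin{prop}\label{rigid}
Let $\Gamma$ be a lattice in $G$ and $(\theta_1,\theta_2)$ an admissible pair. Let $\Gamma$ act on $K^2\otimes K^2$ by $\theta_1\otimes\theta_2$. Then there is no measurable $\Gamma$-equivariant map
$$\Pp\longrightarrow\Prob\big(\Nn(K^2\otimes K^2)\big).$$
\end{prop}

This is modelled on the superrigidity theorem of \cite{BFMS}, and its proof on the use of circles in \cite{MM}. We give a full proof, because $K$ need not be locally compact.

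``Almost every'' always refers to the $G$-invariant measure class of a homogeneous space. Equivariant maps between such spaces respect these classes. We use Moore's theorem: $\Gamma$ is ergodic on $G/L$ for every closed non-compact subgroup $L$ \cite[Theorem 2.2.6]{Zi}. Let $A$ be the group of maps $z\mapsto tz$, $t>0$. Then $G/A$ is the space of triples $(C,z,z')$, where $C$ is an oriented circle and $z\neq z'$ are points of $C$.

\subsection{Boundary maps}
Put $\Nn=\Nn(K^2)$. A seminorm on $K^2$ that is not a norm is determined, up to a factor, by its kernel. Hence
$$\Nn=\Nn^\circ\sqcup\mP^1(K),$$
where $\Nn^\circ$ is the set of classes of norms. The group $GL(2,K)$ acts on $\Nn^\circ$ by isometries of the complete metric
$$d(N,N')=\log\sup(N/N')+\log\sup(N'/N)$$
(compare \cite{GI}). A subgroup of $SL(2,K)$ with a bounded orbit is bounded. This metric is separable. For $K=\R$ or $\C$ this is clear. Otherwise it holds because every norm is within a factor $1+\varepsilon$ of a norm $\max(r_1|y_1|,r_2|y_2|)$ in a suitable basis \cite[2.6.2]{BGR}. In particular the Borel structures of $\Nn^\circ$ and $\mP^1(K)$ agree with those induced by $\Nn$.

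Three distinct points of $\mP^1(K)$ determine a point of $\Nn^\circ$, equivariantly. Indeed, represent them by vectors $y_1,y_2,y_3$ with zero sum, and take the norm $y\mapsto\max_i|\det(y,y_i)|$.

\begin{lem}\label{mautner}
Let $\theta:\Gamma\to SL(2,K)$ be unbounded. Let $(\beta_\omega)_{\omega\in G/A}$ be a measurable equivariant family of finite measures on $\Nn$. Then almost every $\beta_\omega$ is carried by at most two points of $\mP^1(K)$.
\end{lem}

\Dim Suppose not. By ergodicity, either $\beta_\omega(\Nn^\circ)>0$ almost everywhere, or $\beta_\omega^{\otimes3}$ gives positive measure to the triples of distinct points of $\mP^1(K)$ almost everywhere. In both cases we get a measurable equivariant map $f:G\to\Prob(\Nn^\circ)$ which is right $A$-invariant.

The Prokhorov metric $d'$ on $\Prob(\Nn^\circ)$ is bounded, separable and $\Gamma$-invariant. We apply Mautner's argument to
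$$D(g')=\int_{\Gamma\backslash G}d'\big(f(g),f(gg')\big)\,dg .$$
By Lusin's theorem, $D(g')\to0$ as $g'\to1$. Moreover $D$ is invariant under conjugation by $A$. So $D$ vanishes on the upper and lower unipotent subgroups, which are contracted by $A$. The zero set of $D$ is a subgroup, hence it is $G$, and $f$ is essentially constant. Its value is a $\Gamma$-invariant probability measure on $\Nn^\circ$. A ball of measure greater than $1/2$ meets all its translates, so $\Gamma$ has a bounded orbit. This contradicts the hypothesis. \cvd

\begin{lem}\label{boundary}
Let $\theta:\Gamma\to SL(2,K)$ be unbounded and satisfy {\rm (A1)}. There is a measurable equivariant map $\xi:S^2\to\mP^1(K)$ such that:
\begin{enumerate}
\item $\xi(z)\neq\xi(z')$ for almost every $(z,z')$. In particular, for almost every circle $C$, all the fibres of $\xi|_C$ are null in $C$.
\item If $(\beta_{C,z})$ is a measurable equivariant family of finite measures on $\Nn$, indexed by pointed oriented circles, then almost every $\beta_{C,z}$ is carried by $\xi(z)$.
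\item There is no measurable equivariant map $\Pp\to\Prob(\Nn)$.
\end{enumerate}
\end{lem}

\Dim The action of $\Gamma$ on $S^2$ is amenable, so there is a measurable equivariant map $z\mapsto\beta_z\in\Prob(\Nn)$ \cite[4.3.7 and 4.3.9]{Zi}. By Lemma \ref{mautner}, $\beta_z+\beta_{z'}$ is almost surely carried by at most two points of $\mP^1(K)$. If $\beta_z$ had two atoms on a set of positive measure, this pair of points would be essentially independent of $z$, contradicting (A1). So $\beta_z$ is the Dirac mass at a point $\xi(z)$.

The set $\{\xi(z)=\xi(z')\}$ is invariant, and it is not conull by (A1). It is therefore null, and Fubini's theorem gives the rest of (1).

For (2), apply Lemma \ref{mautner} to $\beta_{C,z}+\delta_{\xi(z)}+\delta_{\xi(z')}$. It shows that $\beta_{C,z}$ is carried by $\{\xi(z),\xi(z')\}$ for almost every $z'\in C$. By (1) we can take two such points $z'$ with different images, and (2) follows.

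Finally, by (2) a map as in (3) would send almost every $C$ to the Dirac mass at $\xi(z)$, for almost every $z\in C$. This contradicts (1). \cvd

\subsection{Proof of Proposition \ref{rigid}}
Suppose that $C\mapsto\nu_C$ is such a map. Let $\xi_1$ be the boundary map of $\theta_1$.

\smallskip
{\bf Step 1: $\theta_2$ is unbounded.} Otherwise $K^2$ has a bounded, countable, $\theta_2$-invariant spanning set $Y$. To a seminorm $\psi$ on $K^2\otimes K^2$ associate the non-zero seminorm $y\mapsto\sup_{y'\in Y}\psi(y\otimes y')$ on $K^2$. Pushing $\nu_C$ forward by this equivariant map contradicts Lemma \ref{boundary} (3) for $\theta_1$. So $\theta_2$ also has a boundary map $\xi_2$.

\smallskip
{\bf Step 2: the two boundary maps agree on circles, up to a M\"obius map.} For $z\in C$, restrict $\nu_C$ to the seminorms $\psi$ such that $\psi(\,\cdot\otimes\xi_2(z))$ is non-zero, and push it forward to $\Nn$ by $\psi\mapsto\psi(\,\cdot\otimes\xi_2(z))$. By Lemma \ref{boundary} (2) the result is carried by $\xi_1(z)$. Hence, for almost every $(C,z)$, $\nu_C$-almost every $\psi$ vanishes on the line $\xi_1(z)\otimes\xi_2(z)$.

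The kernel of $\psi$ is a proper subspace. By Fubini's theorem, for almost every $C$ there is therefore a non-zero bilinear form on $K^2\times K^2$ that vanishes on $(\xi_1(z),\xi_2(z))$ for almost every $z\in C$. It is not a product of two linear forms, by Lemma \ref{boundary} (1). So it is non-degenerate, and there is $g_C\in PGL(2,K)$ with
\begin{equation}\label{gC}
\xi_2(z)=g_C\,\xi_1(z)\qquad\text{for almost every } z\in C .
\end{equation}
The element $g_C$ is determined by almost any three points of $C$. Hence it is measurable in $C$, and $g_{\gamma C}=\theta_2(\gamma)g_C\theta_1(\gamma)^{-1}$.

\smallskip
{\bf Step 3: tangent circles.} Consider the pairs $(C,C')$ of circles that are tangent at a point $z$, with matching orientations and with $C'$ on the left of $C$. They form the space $G/U$, where $U$ is the group of real translations. For almost every pair, $g_C^{-1}g_{C'}$ fixes $\xi_1(z)$. Its multiplier at this fixed point is a $\Gamma$-invariant function on $G/U$, and so it is essentially a constant $\kappa\in K^*$. Considering three circles tangent at the same point gives $\kappa^2=\kappa$. Thus $\kappa=1$.

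\smallskip
{\bf Step 4: conclusion.} Fix a generic point $z$, and choose coordinates in which $z$, $\xi_1(z)$ and $\xi_2(z)$ are all at infinity. Then $\xi_1$ and $\xi_2$ become maps $\R^2\to K$, defined almost everywhere. By \eqref{gC}, on almost every line $\xi_2$ is an affine function of $\xi_1$. By Step 3, the linear coefficient depends essentially only on the direction of the line. Choosing three generic directions, we get pairwise independent linear forms $\ell_j$ on $\R^2$, constants $\alpha_j\in K$ and measurable maps $F_j:\R\to K$ such that
\begin{equation}\label{three}
\xi_2-\alpha_j\xi_1=F_j\circ\ell_j\quad\text{almost everywhere},\qquad j=1,2,3.
\end{equation}
We scale the forms so that $\ell_3=\ell_1+\ell_2$.

Suppose that two of the constants are equal, say $\alpha_1=\alpha_2$. Then $F_1\circ\ell_1=F_2\circ\ell_2$ is essentially constant, so $\xi_2=g\xi_1$ for some $g\in PGL(2,K)$. Since $\xi_1$ takes infinitely many essential values, $g$ conjugates $\theta_1$ to $\theta_2$ in $PGL(2,K)$. This contradicts (A3).

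So the $\alpha_j$ are distinct, and $\alpha_3=\tau\alpha_1+(1-\tau)\alpha_2$ with $\tau\neq0,1$. By \eqref{three},
$$F_3(s+t)=\tau F_1(s)+(1-\tau)F_2(t)\qquad\text{for almost every }(s,t).$$
For each $u\in\R$ it follows that $\tau(F_1(s+u)-F_1(s))=F_3(s+t+u)-F_3(s+t)$ for almost every $(s,t)$. The left side depends only on $s$ and the right side only on $s+t$. So $F_1(s+u)-F_1(s)$ is essentially a constant $L_1(u)$. The map $L_1$ is additive and measurable, hence continuous, and $F_1-L_1$ is essentially constant. The same holds for $F_2$. Now
$$(\alpha_2-\alpha_1)\,\xi_1=F_1\circ\ell_1-F_2\circ\ell_2 .$$
After a change on a null set, $\xi_1$ is therefore a constant plus a continuous homomorphism $L:\R^2\to K$, and $L\neq0$ by Lemma \ref{boundary} (1). So $K$ is not totally disconnected. Thus $K=\R$ or $\C$, and $L$ is $\R$-linear. By continuity, $\xi_1\circ\gamma=\theta_1(\gamma)\circ\xi_1$ at every point other than $z$ and $\gamma^{-1}z$.

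If $L$ has rank one, the fibres of $\xi_1$ are parallel lines. Each $\gamma\in\Gamma$ maps all but at most one of them into a line, and these lines do not contain $\gamma^{-1}z$. A circle is mapped into a line only if it passes through $\gamma^{-1}z$. So $\gamma^{-1}z=z$ for all $\gamma$, which is impossible for a lattice.

If $L$ has rank two, then $K=\C$ and $\xi_1$ extends to a homeomorphism of $S^2$ that conjugates each $\gamma$ to $\theta_1(\gamma)$. So $\theta_1(\mu)$ has exactly one fixed point for every parabolic $\mu$. This contradicts (A4). \cvd

\section{Limits of totally geodesic surfaces}\label{LIMIT}

Let $(M_n,\rho_n)$ and $\Sigma_n$ be as in Proposition \ref{key}, with $\rho_n$ normalized as in \eqref{normal}. Let $P_n\subset\Pp$ be the set of oriented planes over $\Sigma_n$, and put $m_n=m_{\Sigma_n}$.

\subsection{Existence of a limit measure}

\begin{lem}\label{exist}
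A subsequence of $(m_n)$ converges vaguely to a non-zero $\Gamma$-invariant measure $m$ on $\Pp$ of finite mass.
\end{lem}

\Dim Let $B\subset G$ be a compact set that injects into $\Gamma\backslash G$. By Chabauty convergence, a fixed neighbourhood of $B$ injects into $\Gamma_n\backslash G$ for all large $n$, and so has $\tilde m_n$-measure at most $1$. Hence the $\tilde m_n$ are locally uniformly bounded, and a subsequence converges to a measure $\tilde m$ with $\tilde m(B)\leq1$ for all such $B$. It is $\Gamma$-invariant by (F1), and the corresponding measure $m$ on $\Pp$ has mass at most $1$. We have to show that $m\neq0$.

Choose $\varepsilon$ smaller than the Margulis constant, and such that the image of $o$ lies in the $\varepsilon$-thick part of every $M_n$. The thin part is a disjoint union of tubes and cusps. On a tube let $\phi=\log\cosh r$, where $r$ is the distance to the core. On a cusp let $\phi$ be a Busemann function that decreases towards the end. In both cases $\phi$ is smooth and $|\nabla\phi|\leq1$. The eigenvalues of its Hessian are
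$$(\cosh^{-2}r,\ \tanh^2r,\ 1)\qquad\text{and}\qquad(0,1,1)$$
respectively. So the Hessian has trace at least $1$ on every tangent $2$-plane, and the restriction of $\phi$ to a totally geodesic surface has Laplacian at least $1$.

Let $\eta$ be the minimum of $1$ and the distance to the thick part. On $\Sigma_n$, which is complete and of finite area, the vector field $\eta\nabla\phi$ is bounded and has bounded divergence. So this divergence integrates to zero, and
$$\area(\Sigma_n\cap\{\eta=1\})\leq\int_{\Sigma_n}\eta\,{\rm div}\nabla\phi=-\int_{\Sigma_n}\nabla\eta\cdot\nabla\phi\leq\area(\Sigma_n\cap\{0<\eta<1\}).$$
Thus at least half of the area of $\Sigma_n$ lies within distance $1$ of the thick part. The thick part is connected, and its diameter is bounded because the volume is. So there is $D$ such that the compact set $\{g\in G\mid d(o,go)\leq D\}$ has $\tilde m_n$-measure at least $1/2$ for all $n$. Hence $m\neq0$. \cvd

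\subsection{The limit measure is atomic}

\begin{prop}\label{atomic}
The measure $m$ is atomic and carried by periodic planes of $\Gamma$.
\end{prop}

\Dim Pass to a subsequence as in Proposition \ref{limitpoint}. For $f\in R$ put $C_f=\sup_n|f(x_n)|_n$. Let $e_1,\dots,e_4$ be the standard basis of $R^2\otimes_RR^2$. Let $\Psi$ be the set of subadditive functions $\psi:R^2\otimes_RR^2\to[0,\infty)$ such that
$$\psi(fw)\leq C_f\,\psi(w)\ \text{ for all } f,w,\qquad \max_i\psi(e_i)=1 .$$
It is a closed subset of a countable product of compact intervals, so it is compact and metrizable. The group $\Gamma$ acts on $\Psi$ by homeomorphisms, through $\Theta_1\otimes\Theta_2$ followed by renormalization. Neither $\Psi$ nor this action depends on $n$.

Let $v\in P_n$. By Lemmas \ref{schur} and \ref{heights} (1), $B_v$ is proportional to a form $B'_v$ with algebraic coefficients. Define $\psi_{n,v}\in\Psi$ by
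$$\psi_{n,v}(w)=\frac{|B'_v(w(x_n))|_n}{\max_i|B'_v(e_i)|_n}.$$
It does not depend on the choice of $B'_v$. By \eqref{equivB} we have $\psi_{n,\rho_n(\gamma)v}=\gamma\cdot\psi_{n,v}$. So the measure
$$\nu_n=\frac1{\area(\Sigma_n)}\sum_{v\in P_n}\delta_{(v,\psi_{n,v})}$$
on $\Pp\times\Psi$ is invariant under each map $(\rho_n(\gamma),\gamma)$, and it projects to $m_n$. Since $\Psi$ is compact, a subsequence converges to a measure $\nu$ that projects to $m$ and is invariant under each $(\rho_0(\gamma),\gamma)$.

Let $\psi$ be a limit of points $\psi_{n,v_n}$ with $n\to\infty$. By Proposition \ref{limitpoint} (1) it satisfies $\psi(fw)=|f(x)|\psi(w)$. In particular $\psi(\sum w_ie_i)\leq\sum|w_i(x)|$. So $\psi(w)$ depends only on $w(x)$, and $\psi$ extends uniquely to a non-zero seminorm on $K^2\otimes K^2$. This seminorm is ultrametric if $K$ is non-Archimedean, by Proposition \ref{limitpoint} (2). Hence $\nu$ is carried by $\Pp\times\Nn(K^2\otimes K^2)$, where $\Gamma$ acts on the second factor by $\theta_1\otimes\theta_2$.

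By Theorem \ref{ratner}, the restriction of $m$ to the set of non-periodic planes is a $G$-invariant measure. If it were non-zero, disintegrating $\nu$ over it would give a measurable equivariant map $\Pp\to\Prob(\Nn(K^2\otimes K^2))$. As $(\theta_1,\theta_2)$ is admissible, this contradicts Proposition \ref{rigid}. \cvd

\subsection{The atoms}
Let $v_0$ be an atom of $m$, and $\Delta=\Gamma_{v_0}$. For large $n$ the group $\rho_n(\Delta)$ is irreducible. So the set $Q_n$ of the planes of $P_n$ that it fixes has at most two elements. We are going to show that the atom comes from $Q_n$.

The group $\Delta$ acts irreducibly on $E=v_0^\perp\subset\mV$. Let $Z$ be the finite-dimensional space of $1$-cocycles $\Delta\to E$. For $w\in E$ let $\partial w$ be the coboundary $\delta\mapsto\delta w-w$. The formula
\begin{equation}\label{action}
(\gamma\cdot\zeta)(\delta)=\zeta(\delta\gamma)-\zeta(\gamma),\qquad\text{that is,}\qquad\gamma\cdot\zeta=\zeta+\partial(\zeta(\gamma)),
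\end{equation}
defines a linear action of $\Delta$ on $Z$. The map $\partial$ is injective and equivariant, and the action on $Z/\partial E$ is trivial.

\begin{lem}\label{noinv}
There is no $\Delta$-invariant probability measure on $\mP(Z)$.
\end{lem}

\Dim A hyperbolic element $\gamma\in\Delta$ has positive eigenvalues on $E$, and hence on $Z$. So every $\gamma$-orbit in $\mP(Z)$ converges to a fixed point, and by Poincar\'e recurrence $\gamma$ fixes the support of any invariant measure pointwise. The hyperbolic elements generate $\Delta$. So such a measure would give a $\Delta$-invariant line $\R\zeta$.

Since $E$ is irreducible, $\zeta\notin\partial E$. Since the action on $Z/\partial E$ is trivial, $\gamma\cdot\zeta=\zeta$ for all $\gamma$. By \eqref{action} this forces $\zeta=0$. \cvd

\begin{prop}\label{atoms}
The sequence $m_n(Q_n)$ does not tend to $0$.
\end{prop}

\Dim Suppose that it does, and put $\alpha=m(\{v_0\})>0$. Choose closed balls $O_n$ about $v_0$, shrinking to $v_0$ slowly enough that $m_n(O_n)\to\alpha$. Put $U_n=(P_n\cap O_n)\setminus Q_n$, so that $m_n(U_n)\to\alpha$.

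Let $\gamma\in\Delta$. The set $\rho_n(\gamma)U_n$ has the same measure as $U_n$. The union of these two sets shrinks to $v_0$, so the upper limit of its measure is at most $\alpha$. Therefore
\begin{equation}\label{almost}
m_n\big(U_n\,\triangle\,\rho_n(\gamma)U_n\big)\to0 .
\end{equation}

Fix generators $\delta_1,\dots,\delta_k$ of $\Delta$, and embed $Z$ in $\mV^k$ by evaluation on them. For $v\in P_n\setminus Q_n$ put
$$\zeta_{n,v}(\delta)=\rho_n(\delta)v-v,\qquad\Phi_n(v)=[\zeta_{n,v}(\delta_1),\dots,\zeta_{n,v}(\delta_k)]\in\mP(\mV^k).$$
The map $\zeta_{n,v}$ is a non-zero cocycle for $\rho_n$, and it satisfies
$$\langle\zeta_{n,v}(\delta),\rho_n(\delta)v+v\rangle=0,\qquad\zeta_{n,\rho_n(\gamma)v}(\delta)=\zeta_{n,v}(\delta\gamma)-\zeta_{n,v}(\gamma).$$
Take any points $v_n\in U_n$, and rescale $\zeta_{n,v_n}$ to have norm $1$ on the generators. A subsequence converges pointwise on $\Delta$ to a non-zero cocycle $\zeta$ for $\rho_0$. By the first identity $\zeta$ takes values in $E$. By the second, along this subsequence
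\begin{equation}\label{graph}
\Phi_n(v_n)\to[\zeta]\qquad\text{and}\qquad\Phi_n(\rho_n(\gamma)v_n)\to[\gamma\cdot\zeta].
\end{equation}

Let $\beta$ be a weak limit of the measures $(\Phi_n)_*(m_n|_{U_n})$. It has total measure $\alpha$, and by \eqref{graph} it is carried by $\mP(Z)$. Let $\varphi$ be a continuous function on $\mP(\mV^k)$, and let $\varphi'$ be a continuous extension of the function $\varphi\circ\gamma$ on $\mP(Z)$. By \eqref{graph}, $\varphi(\Phi_n(\rho_n(\gamma)v))-\varphi'(\Phi_n(v))$ tends to $0$ uniformly on $U_n$. Integrating over $U_n$, and using \eqref{almost} and the invariance of $m_n$, we get $\int\varphi\,d\beta=\int\varphi\circ\gamma\,d\beta$. So $\beta$ is $\Delta$-invariant, contradicting Lemma \ref{noinv}. \cvd

\noindent{\bf Proof of Proposition \ref{key}.} By Lemma \ref{exist} and Proposition \ref{atomic}, $m$ has an atom at a periodic plane $v_0$. Let $\Delta$ be its group. By Proposition \ref{atoms} there is $c>0$ such that, along a subsequence,
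$$c\leq m_n(Q_n)\leq2/\area(\Sigma_n).$$
Thus $Q_n$ is non-empty and the area is bounded. \cvd

\noindent{\bf Proof of Theorem \ref{main1}.} If (1) failed, there would be non-arithmetic manifolds $M_n$ of volume at most $V$, and finite unions $\Sigma_n$ of totally geodesic surfaces in them, with $\area(\Sigma_n)\to\infty$. Each $M_n$ contains only finitely many totally geodesic surfaces \cite[Theorem 1.1]{BFMS}, so we can assume that the $M_n$ are pairwise non-isometric. A subsequence is then a filling sequence, contradicting Proposition \ref{key} (1).

If (2) failed for $M$, there would be a filling sequence with limit $M$ whose terms all contain a totally geodesic surface. By Proposition \ref{key}, $M$ would contain one too. \cvd

\section{One-cusped manifolds}\label{CUSPED}

Let $M=\Gamma\backslash\mh^3$ have one cusp, with peripheral basis $(\mu_1,\mu_2)$. We recall the form of the hyperbolic Dehn filling theorem that we need \cite{Th,NZ}.

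There is a non-constant holomorphic family of representations of $\Gamma$ through $\rho_0$, parametrized by a disc, with characters in $X_0(M)$. On this disc there are holomorphic functions $u_1,u_2$, vanishing at $\rho_0$, such that $\mu_j$ has squared trace $e^{u_j}+e^{-u_j}+2$. The function $u_1$ is a coordinate, and $du_2/du_1$ is not real at $\rho_0$. In particular, every non-trivial peripheral element has non-constant trace on $X_0(M)$.

For all but finitely many slopes $s=(p,q)$, the representation $\rho_s$ is the point of the disc where
\begin{equation}\label{dehn}
p\,u_1(s)+q\,u_2(s)=2\pi i .
\end{equation}
It tends to $\rho_0$ as $s\to\infty$. The image of the peripheral group under $\rho_s$ contains a loxodromic element, so ${\rm Re}\,u_1(s)$ and ${\rm Re}\,u_2(s)$ do not both vanish.

\subsection{Real values of functions on the geometric component}
We use the following result.

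\begin{teo}[{\cite[Theorem 2]{BMZ}}]\label{bmz}
Let $Y$ be a closed irreducible curve, defined over $\Qb$, in a torus $(\C^*)^d$ with $d\geq2$. Assume that $Y$ is not contained in a translate of a proper subtorus. Then only finitely many points of $Y$ lie in an algebraic subgroup of codimension at least $2$.
\end{teo}

\begin{prop}\label{real}
Let $f$ be a non-constant regular function on $X_0(M)$, defined over $\Qb$. Then $f(\rho_s)$ is real for only finitely many slopes $s$.
\end{prop}

\Dim Since $X_0(M)$ is a curve, $e^{u_j}$ is algebraic over $\Qb(f)$. So there are polynomials $\Pi_j(t,y)$ over $\Qb$ such that $\Pi_j(f,e^{u_j})=0$ on the disc, and such that $\Pi_j(t,\cdot)$ is non-zero for every $t$. Put
$$y(s)=\big(e^{u_1(s)},e^{u_2(s)},e^{\overline{u_1(s)}},e^{\overline{u_2(s)}}\big)\in(\C^*)^4 .$$
If $t=f(\rho_s)$ is real, then $(t,y(s))$ satisfies
$$\Pi_1(t,y_1)=\Pi_2(t,y_2)=\bar\Pi_1(t,y_3)=\bar\Pi_2(t,y_4)=0 .$$
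These equations define an algebraic set of dimension at most one.

Suppose that $f(\rho_s)$ is real for infinitely many $s$. Then there is an infinite set $\mathcal S$ of slopes such that the points $y(s)$, $s\in\mathcal S$, lie on one closed irreducible curve $Y\subset(\C^*)^4$ defined over $\Qb$. These points are pairwise distinct and tend to the identity, so $Y$ contains the identity. Let $\mathbb T$ be the smallest subtorus containing $Y$. Then $Y$ lies in no translate of a proper subtorus of $\mathbb T$.

Let $\Lambda\subset\Z^4$ be the lattice of the characters that are trivial on $\mathbb T$. For $(k_1,\dots,k_4)\in\Lambda$ and $s\in\mathcal S$, the number
\begin{equation}\label{log}
k_1u_1(s)+k_2u_2(s)+k_3\overline{u_1(s)}+k_4\overline{u_2(s)}
\end{equation}
lies in $2\pi i\Z$, and it tends to $0$ as $s\to\infty$. Apply this to a basis of $\Lambda$. After removing finitely many slopes from $\mathcal S$, the number \eqref{log} vanishes for all elements of $\Lambda$ and all $s\in\mathcal S$.

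By \eqref{dehn}, the characters $(p,q,0,0)$ and $(0,0,p,q)$ are trivial at $y(s)$ for $s=(p,q)$. So their restrictions to $\mathbb T$ are dependent for all but finitely many $s\in\mathcal S$. This follows from Theorem \ref{bmz} if $\dim\mathbb T\geq2$, and it is automatic if $\dim\mathbb T=1$. For such an $s$ there is $(j,j')\neq(0,0)$ with $(jp,jq,j'p,j'q)\in\Lambda$. Evaluating \eqref{log} at $s$ itself gives $2\pi i(j-j')=0$, so $j=j'$. Evaluating it at any $s'\in\mathcal S$ then gives
$$p\,{\rm Re}\,u_1(s')+q\,{\rm Re}\,u_2(s')=0 .$$
This holds for at least two different slopes $(p,q)$. Hence ${\rm Re}\,u_1(s')={\rm Re}\,u_2(s')=0$, a contradiction. \cvd

\subsection{Proof of Theorem \ref{main2}}
We saw in Section \ref{I-cusped} that the surfaces $S(s)$ are totally geodesic. Suppose that there are infinitely many slopes $s_n$ such that $M(s_n)$ contains a totally geodesic surface $\Sigma_n$ which is not of this form. By Proposition \ref{key}, $M$ contains a totally geodesic surface $S$, with group $\Delta$, such that $\rho_{s_n}(\Delta)$ fixes an oriented plane $v_n$ over $\Sigma_n$ for infinitely many $n$.

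For these $n$ the traces of $\rho_{s_n}(\Delta)$ are real. By Proposition \ref{real}, the trace of every element of $\Delta$ is constant on $X_0(M)$. In particular $\Delta$ contains no parabolic element. So $S$ is closed and rigid. The plane $v_n$ is the unique plane preserved by $\rho_{s_n}(\Delta)$, and hence $\Sigma_n=S(s_n)$. This is a contradiction. \cvd

\begin{remark}{\rm {\it Problems and perspectives.}

{\bf a)} The constant $A(V)$ comes from a compactness argument, and coverings show that it grows at least linearly.
\begin{prob}
Find an explicit bound for $A(V)$. Is it linear in $V$?
\end{prob}

{\bf b)} Proposition \ref{key} holds for any number of cusps, but Proposition \ref{real} does not. If a reflection of $M$ exchanges two cusps, its fixed surface stays totally geodesic in every hyperbolic filling along mirror-image slopes, whether or not its shape changes.
\begin{prob}
When $M$ has several cusps, describe the sets of slopes for which a given totally geodesic surface of $M$ stays totally geodesic.
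\end{prob}}
\end{remark}

\section{Examples}\label{EXAMPLES}

A rigid surface is visible at every point of the geometric component, so one point is enough to exclude all of them.

\begin{lem}\label{test}
Suppose that $X_0(M)$ contains the character of a representation $\rho$ whose image is virtually solvable or contained in $SU(2)$. Then $M$ has no rigid surface. Consequently, all but finitely many fillings of $M$ contain no totally geodesic surface.
\end{lem}

\Dim Let $\Delta$ be the group of a rigid surface. The restrictions of $\rho$ and $\rho_0$ to $\Delta$ have the same character, and the second is irreducible, so they are conjugate. Then $\rho(\Delta)$ is unbounded and contains a non-abelian free group, contrary to the hypothesis. The last claim follows from Theorem \ref{main2}. \cvd

\subsection{Two-bridge knot complements}
We prove Corollary \ref{twobridge}. Let $M$ be the complement of a hyperbolic two-bridge knot, with meridian $\mu$. If the trace of $\mu$ were finite at an ideal point of $X_0(M)$, then $M$ would contain a closed essential surface, or the meridian would be a boundary slope \cite[Proposition 1.3.9]{CGLS}. Both are excluded by \cite{HT}. So the trace of $\mu$ is a proper, and hence surjective, map $X_0(M)\to\C$.

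Take a representation $\rho$ with character in $X_0(M)$ and $\tr\rho(\mu)=0$. The knot group is generated by two conjugates of $\mu^{\pm1}$, so the image of $\rho$ in $PSL(2,\C)$ is generated by two involutions. It is therefore virtually cyclic, and Lemma \ref{test} applies. \cvd

This covers the figure-eight knot and the knot $5_2$, two of the three examples studied in \cite{BB}.

\subsection{The sister of the figure-eight knot complement}
The third example is the manifold $M_1=m003$. It is the once-punctured torus bundle whose monodromy is minus that of the figure-eight knot complement $M_0$. So $M_0$ and $M_1$ have a common one-cusped double cover $M'$. Up to the signs that come from the choice of lifts, restriction gives non-constant, hence dominant, maps of curves $X_0(M_j)\to X_0(M')$.

On an irreducible curve of characters, an element has constant trace if and only if some non-zero power of it does. Hence a plane lies over a rigid surface of $M_j$ if and only if it lies over a rigid surface of $M'$. Since $M_0$ has no rigid surface, neither has $M_1$. So all but finitely many fillings of $m003$ contain no totally geodesic surface.

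\begin{thebibliography}{99}

\bibitem{BDL} U. Bader, B. Duchesne, J. L\'ecureux, {\it Almost algebraic actions of algebraic groups and applications to algebraic representations}, Groups Geom. Dyn. 11 (2017), 705--738.

\bibitem{BFMS} U. Bader, D. Fisher, N. Miller, M. Stover, {\it Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021), 837--861.

\bibitem{BB} S. Baseilhac, R. Benedetti, {\it Analytic families of quantum hyperbolic invariants}, Algebr. Geom. Topol. 15 (2015), 1983--2063; arXiv:1212.4261.

\bibitem{BP} R. Benedetti, C. Petronio, {\it Lectures on hyperbolic geometry}, Springer (1992).

\bibitem{Ber} V. G. Berkovich, {\it Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc. (1990).

\bibitem{Bi} Y. Bilu, {\it Limit distribution of small points on algebraic tori}, Duke Math. J. 89 (1997), 465--476.

\bibitem{BMZ} E. Bombieri, D. Masser, U. Zannier, {\it Intersecting a curve with algebraic subgroups of multiplicative groups}, Internat. Math. Res. Notices (1999), no. 20, 1119--1140.

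\bibitem{BGR} S. Bosch, U. G\"untzer, R. Remmert, {\it Non-Archimedean analysis}, Springer (1984).

\bibitem{Br} E. Breuillard, {\it A height gap theorem for finite subsets of $GL_d(\Qb)$ and nonamenable subgroups}, Ann. of Math. 174 (2011), 1057--1110.

\bibitem{Ca} D. Calegari, {\it Real places and torus bundles}, Geom. Dedicata 118 (2006), 209--227.

\bibitem{CGLS} M. Culler, C. McA. Gordon, J. Luecke, P. B. Shalen, {\it Dehn surgery on knots}, Ann. of Math. 125 (1987), 237--300.

\bibitem{FLMS} D. Fisher, J.-F. Lafont, N. Miller, M. Stover, {\it Finiteness of maximal geodesic submanifolds in hyperbolic hybrids}, J. Eur. Math. Soc. 23 (2021), 3591--3623.

\bibitem{GI} O. Goldman, N. Iwahori, {\it The space of $\mathfrak p$-adic norms}, Acta Math. 109 (1963), 137--177.

\bibitem{HT} A. Hatcher, W. Thurston, {\it Incompressible surfaces in $2$-bridge knot complements}, Invent. Math. 79 (1985), 225--246.

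\bibitem{Je} B. Jeon, {\it The unlikely intersection theory and the cosmetic surgery conjecture}, preprint (2016).

\bibitem{LP} K. Le, R. Palmer, {\it Totally geodesic surfaces in twist knot complements}, Pacific J. Math. 319 (2022), 153--179.

\bibitem{LM} E. Lindenstrauss, A. Mohammadi, {\it Polynomial effective density in quotients of $\mh^3$ and $\mh^2\times\mh^2$}, Invent. Math. 231 (2023), 1141--1237.

\bibitem{MR} C. Maclachlan, A. W. Reid, {\it The arithmetic of hyperbolic $3$-manifolds}, Springer (2003).

\bibitem{MM} G. Margulis, A. Mohammadi, {\it Arithmeticity of hyperbolic $3$-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems 42 (2022), 1188--1219.

\bibitem{MS} J. W. Morgan, P. B. Shalen, {\it Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. 120 (1984), 401--476.

\bibitem{MoS} S. Mozes, N. Shah, {\it On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995), 149--159.

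\bibitem{NR} W. D. Neumann, A. W. Reid, {\it Rigidity of cusps in deformations of hyperbolic $3$-orbifolds}, Math. Ann. 295 (1993), 223--237.

\bibitem{NZ} W. D. Neumann, D. Zagier, {\it Volumes of hyperbolic three-manifolds}, Topology 24 (1985), 307--332.

\bibitem{Ra} M. Ratner, {\it On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991), 545--607.

\bibitem{Re} A. W. Reid, {\it Totally geodesic surfaces in hyperbolic $3$-manifolds}, Proc. Edinburgh Math. Soc. 34 (1991), 77--88.

\bibitem{Th} W. P. Thurston, {\it The geometry and topology of three-manifolds}, Princeton lecture notes (1979).

\bibitem{Zi} R. J. Zimmer, {\it Ergodic theory and semisimple groups}, Birkh\"auser (1984).

\end{thebibliography}

\end{document}
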